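\documentclass{amsart}

\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem}

\setlist[itemize]{label=--}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
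\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\sh}[1]{\mathcal{#1}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Selmer groups and quadratic twists of triple product $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that a central zero of the triple product $L$-function of three newforms with trivial character, not all of weight 2, forces the Bloch--Kato Selmer group to be non-zero at every good prime. A similar result holds for the product of a newform with an orthogonal cusp form of any rank. For odd levels and under a genericity condition modulo 2, we deduce that a triple product $L$-function of root number $+1$ has infinitely many non-vanishing quadratic twists. If the Hecke eigenvalues lie in $\Q_2$, then almost all twists of root number $+1$ by discriminants prime to twice the levels are non-vanishing.
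\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A primitive self-dual $L$-function with root number $+1$ is expected to have infinitely many quadratic twists which do not vanish at the centre. Following Goldfeld, one even expects this for almost all twists with root number $+1$. Analytic methods give infinitely many such twists in degree two, and for self-dual forms on $\GL_3$. They rely on a moment computation, which becomes inaccessible as the degree grows.

For motivic $L$-functions, the Bloch--Kato conjecture offers a second route: find twists with trivial Selmer group, and prove that a central zero would produce a Selmer class. The second step has to be carried out at the prime 2, for root number $+1$, and with no control on the slopes.

In this paper, we carry out both steps for the triple product $L$-function, which has degree eight. The construction of Selmer classes works at every good prime, and it applies to Rankin--Selberg $L$-functions of arbitrarily large degree.

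\subsection{Main results}
Throughout, a \emph{newform} is a holomorphic cuspidal newform of even weight and trivial character. All $L$-functions are normalized to have centre $\frac12$. Given a prime $p$ and an isomorphism $\overline{\Q}_p\simeq\C$, let $V_f$ be the Galois representation of a newform $f$, twisted so that its determinant is the cyclotomic character.

For a triple $\mb{f}=(f_1,f_2,f_3)$ of newforms, put
\[
  L(s,\mb{f})=L(s,f_1\times f_2\times f_3),\qquad V_{\mb{f}}=V_{f_1}\otimes V_{f_2}\otimes V_{f_3}(-1),
\]
and let $\varepsilon(\mb{f})$ be the root number. If $d$ is a fundamental discriminant, then $\mb{f}_d$ denotes the triple obtained by twisting one of the forms by the quadratic character $\chi_d$. For the non-vanishing theorem, we take $p=2$ and impose the following condition.

\begin{assumption}\label{ass:Residual}
  The levels $N_i$ of the $f_i$ are odd. The three mod 2 representations $\bar\rho_{f_i}$ are absolutely irreducible, and the image of $\Gal_\Q$ under their direct sum is the product of their images.
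\end{assumption}

\begin{theorem}\label{thm:Twists}
  Let $\mb{f}$ be a triple of newforms, not all of weight 2, satisfying Assumption~\ref{ass:Residual}.
  \begin{enumerate}
    \item If $\varepsilon(\mb{f})=+1$, then there exists $\delta>0$ such that
    \[
      \#\big\{0<d\leq X\,\big|\,L(\tfrac12,\mb{f}_d)\neq0\big\}\gg\frac{X}{(\log X)^{1-\delta}}.
    \]
    \item Suppose the Hecke eigenvalues of the $f_i$ lie in $\Q_2$. Then for a density one subset of the fundamental discriminants $d$ prime to $2N_1N_2N_3$, we have
    \[
      L(\tfrac12,\mb{f}_d)\neq0\iff\varepsilon(\mb{f}_d)=+1.
    \]
  \end{enumerate}
\end{theorem}

The main input is the next theorem, in which $p$ is arbitrary. It concerns \emph{admissible} representations $\Pi$ of $\GL_N$ (Definition~\ref{defn:Admissible}). These include all self-dual cuspidal representations which are unramified at $p$ and whose infinitesimal character consists of distinct integers.

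\begin{theorem}\label{thm:Converse}
  Let $h$ be a newform of weight $k$ and level prime to $p$, and let $\Pi$ be admissible. If $k=2$, suppose that $0$ is not repeated in the infinitesimal character of $\Pi_\infty$. Then
  \[
    L(\tfrac12,h\times\Pi)=0\implies\h^1_f(\Q,V_h\otimes V_\Pi)\neq0.
  \]
\end{theorem}

\begin{cor}\label{cor:Triple}
  Let $\mb{f}$ be a triple of newforms of levels prime to $p$, not all of weight 2. If $L(\frac12,\mb{f})=0$, then $\h^1_f(\Q,V_{\mb{f}})\neq0$.
\end{cor}

\begin{remark}
  \begin{enumerate}
    \item Theorem~\ref{thm:Converse} and Corollary~\ref{cor:Triple} make no assumption on the root number, the slopes at $p$, the Galois image, or the ramification away from $p$. The Hodge--Tate weights of $V_h\otimes V_\Pi$ may be repeated.
    \item We use Arthur's classification \cite{Arthur} for split symplectic groups. Its remaining inputs are supplied by the preprints \cite{AGIKMS,HD}.
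  \end{enumerate}
\end{remark}

\subsection{Examples}
The elliptic curves of conductors $11$, $37$, $53$ have mod 2 image $S_3$, with quadratic subfields $\Q(\sqrt{-11})$, $\Q(\sqrt{37})$, $\Q(\sqrt{-53})$. The last curve is ordinary at 2, and its Hida family is \'etale over weight space at weight 2. Let $f_1,f_2$ come from curves of conductors $11$ and $37$. Let $f_3$ be a member of the Hida family whose weight is larger than 2 and 2-adically close to 2. Then part (2) of Theorem~\ref{thm:Twists} applies. The weights are unbalanced and the levels are coprime, so every twist has root number $+1$. Hence $L(\frac12,\mb{f}_d)\neq0$ for almost all $d$ prime to $2\cdot11\cdot37\cdot53$.

In Theorem~\ref{thm:Converse}, we may take $\Pi$ to be an even symmetric power of a non-CM newform \cite{NTSym}. In particular, the theorem applies to $E\times\Sym^{2j}E'$ for all $j$, where $E,E'$ are elliptic curves over $\Q$ with good reduction at $p$ and $E'$ does not have CM.

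\subsection{Idea of proof}
The proof of Theorem~\ref{thm:Twists} has an automorphic half and a Galois-theoretic half.

\subsubsection{A cusp form attached to the zero}
Let $\tau$ be the automorphic representation generated by $h$, and suppose for simplicity that $N$ is odd. We consider the Arthur parameter $\tau[2]\boxplus\Pi$ for a symplectic group. For either root number, its packet has an automorphic member with non-zero coherent cohomology. If the central value vanishes, then the relevant Eisenstein series has no pole, so this member is cuspidal.

The resulting cusp form is not tempered, and in general it is not holomorphic. However, it lies in \emph{interior} cohomology, so the higher Coleman theory of Boxer--Pilloni \cite{BP} deforms it into a family of tempered forms. Ribet's method then gives an extension class for $V_h\otimes V_\Pi$ or for $V_h\otimes V_h$.

\begin{observation}[cf.~\S\ref{ss:Extension}]
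  At each bad prime, including $p$, the Selmer condition on this class is forced by a single Hecke eigenvalue, read on the exterior square of the family of Galois representations.
\end{observation}

\noindent The Selmer group of $V_h\otimes V_h$ is known to vanish, so the class is the one we want.

\subsubsection{Twisting the Selmer group}
We twist by primes whose Frobenius has no fixed vector modulo 2. Such twists preserve the 2-Selmer group, and they change the Cassels--Tate pairing by a sum of local terms governed by the Chebotarev density theorem. If the Selmer rank is even, we can make the pairing non-degenerate, and Corollary~\ref{cor:Triple} gives a non-vanishing twist. In particular, the root number is $+1$ in this case.

It remains to exclude an odd Selmer rank with root number $+1$. For this, we move between balanced and unbalanced weights in a product of Coleman families, which reverses both the parity and the root number.

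\subsection{Related works}
\subsubsection{Non-vanishing of twists}
For $\GL_2$, see \cite{FH} and the references there, and for self-dual forms on $\GL_3$, see \cite{CD,KL}. Radziwi\l\l--Yang treat $\GL_4$, using Dirichlet characters of arbitrary order \cite{RY}. We do not know of an earlier result on the quadratic twists of a general triple product.

Smith determined the distribution of $2^\infty$-Selmer groups in very general twist families \cite{Smith}, and part (2) of Theorem~\ref{thm:Twists} uses his theorem. For elliptic curves, the passage from Smith's work to $L$-values by means of a 2-converse theorem is the subject of \cite{BT,OA}.

\subsubsection{Construction of Selmer classes}
The method of deforming non-tempered forms is due to Skinner--Urban \cite{SU1,SU2} and Bella\"iche--Chenevier \cite{BC}, and it relies on Kisin's interpolation of crystalline periods \cite{Kisin}. The works \cite{SU1,BC}, as well as Mundy's work on the symmetric cube \cite{MundyG2}, require the root number to be $-1$. Both signs are allowed in \cite{SU2} and in Wan's work on ordinary forms \cite{Wan}, which concern standard $L$-functions of unitary groups in regular weight. For the opposite implication in the Rankin--Selberg setting, see \cite{LTXZZ}.

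The idea of controlling monodromy at a bad prime by comparing a Hecke eigenvalue with purity appears in \cite{MundyMonodromy}, for Levi subgroups with a $\GL_1$-factor. We need a $\GL_2$-factor and give a direct argument.

\subsubsection{Selmer groups in families}
Our computation in \S\ref{ss:Variation} adapts to Bloch--Kato Selmer groups a technique developed for abelian varieties by Smith, Harpaz, and Morgan, cf.~\cite{Morgan}. The use of $p$-adic families to compare parities goes back to Nekov\'a\v{r} \cite{Nekovar}, and to Pottharst--Xiao in the finite slope case \cite{PX}.

\subsubsection{Remaining cases}
Our method does not treat three forms of weight 2. The infinitesimal character is then $(1,1,0,0)$, which is too singular to occur in coherent cohomology. We also need the base field to be $\Q$, since units would otherwise contribute to the Selmer group of $V_h\otimes V_h$.

\section{Arthur parameters}\label{sec:Parameters}
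\subsection{Notations}
Galois representations have coefficients in a finite extension $L/\Q_p$, which we enlarge as needed. Local class field theory sends uniformizers to geometric Frobenius elements, and $\Phi_\ell$ denotes a Frobenius lift corresponding to $\ell\in\Q_\ell^\times$. For $a\in\frac12\Z$, let $I(a)=\Ind_{\C^\times}^{W_\R}(z/\bar z)^a$. Thus $I(0)=1\oplus\sgn$, and a newform of weight $k$ has archimedean parameter $I(\frac{k-1}{2})$.

Let $\Pi$ be an isobaric representation of $\GL_N(\A)$, unramified at $p$. A semisimple Galois representation $V_\Pi$ is \emph{attached} to $\Pi$ if it is crystalline at $p$, and its Frobenius semisimplified Weil--Deligne representation at every prime is the Langlands parameter of $\Pi$. If $\Pi$ is tempered, then $V_\Pi$ is pure of weight 0 at every prime. Purity passes to tensor products and direct summands. Writing $\mathsf{N}$ for the monodromy operator, we have the following consequence of the definition.
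\begin{equation}\label{eqn:Purity}
  \text{In a pure representation of weight $w$, the eigenvalues of $\Phi_\ell$ on $\ker\mathsf{N}$ have absolute value $\leq\ell^{w/2}$.}
\end{equation}

\begin{definition}\label{defn:Admissible}
  A self-dual cuspidal representation $\Pi$ of $\GL_N(\A)$, unramified at $p$, is \emph{admissible} if
  \begin{enumerate}
    \item the parameter of $\Pi_\infty$ is a multiplicity-free sum of representations among $1$, $\sgn$, and $I(a)$ with $a\in\Z_{\geq1}$;
    \item $\Pi$ is tempered and has an attached Galois representation $V_\Pi$.
  \end{enumerate}
\end{definition}

Condition (1) forces $\Pi$ to be of orthogonal type, by \cite[Theorem 1.4.2]{Arthur}. If the infinitesimal character of $\Pi_\infty$ consists of distinct integers, then a twist of $\Pi$ is regular algebraic. Both conditions then hold, by Clozel's purity lemma and the results collected in \cite[Theorem 2.1.1]{BLGGT}.

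\begin{proof}[Proof of Corollary~\ref{cor:Triple}, assuming Theorem~\ref{thm:Converse}]
  Let $k_i$ be the weight of $f_i$, ordered so that $k_3\geq4$. The isobaric representation $f_1\boxtimes f_2$ of $\GL_4$ exists by \cite{Ramakrishnan}. Its archimedean parameter $I(\frac{k_1+k_2-2}{2})\oplus I(\frac{|k_1-k_2|}{2})$ is multiplicity-free, so each cuspidal constituent is self-dual and satisfies (1).

  A constituent which contains both $1$ and $\sgn$ is either $f_1\boxtimes f_2$ itself or comes from a holomorphic form of weight one, and (2) holds in both cases. The other constituents are regular. We apply the theorem to $h=f_3$ and a constituent $\Pi$ with $L(\frac12,h\times\Pi)=0$.
\end{proof}

\subsection{The global parameter}\label{ss:Parameter}
From now until the end of Section~\ref{sec:Construction}, let $h$ and $\Pi$ be as in Theorem~\ref{thm:Converse}. Let $\tau$ be the unitary cuspidal representation generated by $h$.

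If $N$ is odd, put $\Pi^+=\Pi$. If $N$ is even, use \cite[Theorem B]{FH} to choose a quadratic character $\chi$, unramified at $p$, with $L(\frac12,\tau\otimes\chi)\neq0$, and put $\Pi^+=\Pi\boxplus\chi$. In this case, Kato's theorem \cite[Theorem 14.2]{Kato} gives
\begin{equation}\label{eqn:Kato}
  \h^1_f(\Q,V_h\otimes\chi)=0.
\end{equation}
The rank of $\Pi^+$ is odd, say $2n-3$. Twisting $\tau$, $\Pi$, and $\chi$ by the central character of $\Pi^+$ does not change the tensor products above, so we may assume that this character is trivial. Then
\[
  \psi=\tau[2]\boxplus\Pi^+
\]
is a discrete Arthur parameter for $G=\Sp_{2n}$.

Let $s_\tau$ be the element of the dual group which acts by $-1$ on $\tau[2]$ and trivially on the other summands. If $N$ is even, define $s_\Pi$ similarly. These elements generate the group $\sh{S}_\psi$, and $s_\tau$ is Arthur's element $s_\psi$. The only property of Arthur's sign character that we need is
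\begin{equation}\label{eqn:Sign}
  \varepsilon_\psi(s_\tau s_\Pi)=\varepsilon(\tfrac12,\tau\otimes\chi)=1\qquad(N\text{ even}).
\end{equation}

Let $P\subseteq G$ be the standard parabolic subgroup with Levi factor $\GL_2\times\Sp_{2n-4}$, and let
\[
  \beta(a)=\diag(a,a,1,\dots,1,a^{-1},a^{-1}).
\]
By an \emph{exponent} of a representation of $G(\Q_\ell)$ or $\GSp_{2n}(\Q_\ell)$, we mean an eigenvalue of $\beta(\ell)$ on its normalized Jacquet module along $P$.

\section{Local computations}\label{sec:Local}
\subsection{The archimedean packet}
We look for members of the packet of $\psi_\infty$ with non-zero elliptic character. We find them by comparison with the \emph{tempered} parameter
\[
  \phi=I(\tfrac k2)\oplus I(\tfrac k2-1)\oplus\Pi^+_\infty,
\]
which has the same infinitesimal character. Letting $s_\tau$ act by $-1$ on the first two summands, we get a map from $\sh{S}_\psi$ to the component group $\sh{S}_\phi$. Members of either packet therefore define characters $\bra\,\cdot\,,\pi\ket$ of $\sh{S}_\psi$. We write $\Theta_\pi$ for the restriction of the character of $\pi$ to the regular elliptic set.

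\begin{lemma}\label{lem:Tempered}
  The sum of the $\Theta_\pi$, over the members $\pi$ of the packet of $\phi$ with $\bra\,\cdot\,,\pi\ket=\varepsilon_\psi$, is non-zero.
\end{lemma}
\begin{proof}
  An element of $\sh{S}_\psi$ is trivial in $\sh{S}_\phi$ exactly when every irreducible summand of its $(-1)$-eigenspace has even multiplicity. This fails for $s_\tau$ and $s_\Pi$. By \eqref{eqn:Sign}, the character $\varepsilon_\psi$ is thus trivial on the kernel of $\sh{S}_\psi\to\sh{S}_\phi$. The packet of $\phi$ is in bijection with the characters of $\sh{S}_\phi$, so the sum is non-empty.

  There is an element $s\in\sh{S}_\psi$ both of whose eigenspaces on $\phi$ are multiplicity-free. Indeed, take $s=s_\Pi$ if $\Pi_\infty$ contains both $1$ and $\sgn$, in which case $k\geq4$ by hypothesis. Otherwise take $s=s_\tau$. In particular,
  \[
    \phi=\phi_0\oplus2\phi_1\oplus\cdots\oplus2\phi_c,
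  \]
  where $\phi_1,\dots,\phi_c$ are irreducible and $\phi_0\oplus\phi_1\oplus\cdots\oplus\phi_c$ is multiplicity-free.

  Each discrete series $\pi_0$ in the packet of $\phi_0$, together with $\phi_1,\dots,\phi_c$, induces to a sum of $2^c$ members of the packet of $\phi$, and this partitions the packet \cite{Shelstad}. The $R$-group is the quotient $\{\pm1\}^c$ of $\sh{S}_\phi$ given by the determinants on the factors $\mathrm{O}(2)$ of the centralizer. Its only regular element is $(-1,\dots,-1)$, which is the image of $s$. Put
  \[
    e(\pi_0)=\sum_{\pi\text{ induced from }\pi_0}\bra s,\pi\ket\Theta_\pi.
  \]
  By \cite[\S\S2, 3, 6]{ArthurElliptic}, the $e(\pi_0)$ are linearly independent, and the analogous sums for non-regular elements of the $R$-group vanish on the elliptic set. Fourier inversion gives $\Theta_\pi=2^{-c}\bra s,\pi\ket e(\pi_0)$. The sign $\bra s,\pi\ket$ equals $\varepsilon_\psi(s)$ for all terms of our sum, so there is no cancellation.
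\end{proof}

\begin{prop}\label{prop:Archimedean}
  The packet of $\psi_\infty$ contains a representation $\sigma_\infty$ with $\bra\,\cdot\,,\sigma_\infty\ket=\varepsilon_\psi$ and $\h^*(\mathfrak{p}^-,\sigma_\infty)\neq0$, where $\mathfrak{p}^-$ is the antiholomorphic tangent space of the Siegel upper half space.
\end{prop}
\begin{proof}
  The representation $\tau_\infty|\cdot|^{1/2}\times\tau_\infty|\cdot|^{-1/2}$ of $\GL_4(\R)$ has length two, cf.~\cite{Tadic}. Its quotient is the Speh representation, and its subrepresentation is tempered with parameter $I(\frac k2)\oplus I(\frac k2-1)$. Both remain irreducible after induction with a tempered representation. The Whittaker normalized twisted action on a standard module restricts to the Whittaker normalized action on its generic subrepresentation, and it defines the action on its Langlands quotient \cite[\S2.2]{Arthur}. So the two twisted characters add up to that of the standard module.

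  Let $s\in\sh{S}_\psi$. Apply this to the factor of the endoscopic group of $s$ which contains $\tau[2]$. By \cite[Theorem 2.2.1]{Arthur}, the stable characters defined there by $\psi_\infty$ and $\phi$ add up to a character induced from a proper Levi subgroup. Endoscopic transfer commutes with induction, and properly induced characters vanish on the elliptic set. The character identities in the same theorem now give
  \[
    \sum_{\sigma}\bra s_\tau s,\sigma\ket\Theta_\sigma=-\sum_{\pi}\bra s,\pi\ket\Theta_\pi\qquad(s\in\sh{S}_\psi),
  \]
  where $\sigma$ and $\pi$ run over the packets of $\psi_\infty$ and $\phi$. Take the $\varepsilon_\psi$-component in the variable $s$. By Lemma~\ref{lem:Tempered}, some $\sigma_\infty$ with character $\varepsilon_\psi$ has $\Theta_{\sigma_\infty}\neq0$.

  On the regular elements of the compact Cartan subgroup, the character of $\sum_i(-1)^i\h^i(\mathfrak{p}^-,\sigma_\infty)$ is the product of $\Theta_{\sigma_\infty}$ with the character of $\sum_i(-1)^i\wedge^i(\mathfrak{p}^-)^\vee$, cf.~\cite[\S8]{Vogan}. This product is non-zero.
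\end{proof}

\subsection{Exponents of tempered representations}
\begin{lemma}\label{lem:Jacquet}
  Let $\sigma$ be an irreducible tempered representation of $G(\Q_\ell)$, and view its parameter $\varphi$ as a Weil--Deligne representation of dimension $2n+1$. Every exponent of $\sigma$ is an eigenvalue of $\Phi_\ell$ on $\ker(\mathsf{N}\,|\wedge^2\varphi)$.
\end{lemma}
\begin{proof}
  An exponent is the value at $\ell$ of the central character of some $\rho$, where $\rho\otimes\sigma_0$ is an irreducible subquotient of the Jacquet module. Let $\rho_1,\dots,\rho_m$, with $m\in\{1,2\}$, be the cuspidal support of $\rho$, in an order which occurs in its Jacquet module. The partial Jacquet functor $\Jac_{\rho_m}\circ\cdots\circ\Jac_{\rho_1}$ is non-zero on $\sigma$, hence on the sum of the members of its packet.

  These functors commute with twisted endoscopic transfer \cite[\S6]{Xu}. Therefore, some Jacquet module of the representation of $\GL_{2n+1}(\Q_\ell)$ with parameter $\varphi$ has a subquotient beginning with $\rho_1\otimes\cdots\otimes\rho_m$. This representation is induced from discrete series, each of which is given by a segment. By the geometric lemma, $\rho_1,\dots,\rho_m$ are obtained by successively removing from a segment its member with the largest exponent. That member corresponds to the kernel of $\mathsf{N}$ on the segment.

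  It follows that $\varphi$ has a two-dimensional subrepresentation $U$ whose determinant is the central character of $\rho$. The line $\wedge^2U$ has the required properties.
\end{proof}

\section{Construction of Selmer classes}\label{sec:Construction}
We now assume that $L(\frac12,\tau\times\Pi)=0$ and prove Theorem~\ref{thm:Converse}.

\subsection{A non-tempered cusp form}
\begin{prop}\label{prop:Cuspidal}
  There exists a cuspidal representation $\sigma$ of $G(\A)$ with parameter $\psi$ such that $\h^*(\mathfrak{p}^-,\sigma_\infty)\neq0$, and $\ell$ is an exponent of $\sigma_\ell$ for every prime $\ell$. Moreover, $\sigma_p$ is a subquotient of an unramified principal series.
\end{prop}
\begin{proof}
  Let $\pi_\ell$ be the member of the tempered packet of $\Pi^+_\ell$ with trivial character. Let $\sigma_\ell$ be the Langlands quotient of $\Ind_P^G(\tau_\ell|\det|^{1/2}\otimes\pi_\ell)$. By \cite[Proposition 7.4.1]{Arthur}, it lies in the packet of $\psi_\ell$ and has trivial character. It embeds in $\Ind_P^G(\tau_\ell|\det|^{-1/2}\otimes\pi_\ell)$, so $\ell$ is an exponent by Frobenius reciprocity. The last assertion also follows. Take $\sigma_\infty$ from Proposition~\ref{prop:Archimedean}. By the multiplicity formula \cite[Theorem 1.5.2]{Arthur}, $\sigma=\otimes_v\sigma_v$ occurs in the discrete spectrum.

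  Suppose that $\sigma$ is residual, with cuspidal support $\rho_1\otimes\cdots\otimes\rho_m\otimes\pi'$. Let $\Psi$ be the isobaric transfer of $\pi'$. Strong multiplicity one for isobaric representations gives
  \[
    \tau|\det|^{1/2}\boxplus\tau|\det|^{-1/2}\boxplus\Pi^+=(\rho_1\boxplus\rho_1^\vee)\boxplus\cdots\boxplus(\rho_m\boxplus\rho_m^\vee)\boxplus\Psi.
  \]
  The constituents of $\Pi^+$ are self-dual and occur once, so $m=1$, $\rho_1=\tau|\det|^{\pm1/2}$, and $\Psi=\Pi^+$. In particular, $\pi'$ is tempered at every place.

  By Langlands's description of the residual spectrum, the intertwining operator on $\Ind_P^G(\tau|\det|^s\otimes\pi')$ has a pole at $s=\frac12$. On a factorizable section, this operator is a product of finitely many local operators with
  \[
    \frac{L^S(s,\tau\times\Pi^+)\,\zeta^S(2s)}{L^S(s+1,\tau\times\Pi^+)\,\zeta^S(2s+1)}
  \]
  for some finite set of places $S$. The local operators are holomorphic at $s=\frac12$ since the inducing data are tempered. The denominator is non-zero there, and the simple pole of $\zeta^S(2s)$ is cancelled by the zero of $L^S(s,\tau\times\Pi)$. This is a contradiction.
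\end{proof}

By \cite[Theorem 4.14]{HS}, $\sigma$ occurs in the restriction of a cuspidal representation $\tilde\sigma$ of $\GSp_{2n}(\A)$. After twisting by a character of the similitude factor, we may assume that $\tilde\sigma_p$ has an Iwahori fixed vector and that $\tilde\sigma_\infty$ has non-zero coherent cohomology in some algebraic weight $\kappa$.

Recall that interior coherent cohomology is the image of the cohomology of the subcanonical extension in that of the canonical extension. It contains the contribution of the cuspidal spectrum, and it is a subquotient of the contribution of the discrete spectrum \cite[Theorem 2.7]{Harris}. Thus $\tilde\sigma$ occurs in the interior cohomology of the Siegel variety.

\subsection{\texorpdfstring{$p$}{p}-adic deformation}
Put $A=V_h^\vee$. It is absolutely irreducible and pure of weight 1, and $\Phi_\ell$ acts on $\det A=L(-1)$ by $\ell$. For a character $\delta$ of $\Q_p^\times$, let $\sh{R}(\delta)$ be the associated $(\varphi,\Gamma)$-module, with the conventions of \cite{KPX}. If $\delta(a)=a^m\eta(a)$ with $\eta$ unramified, then $D_\cris(\sh{R}(\delta))$ has Frobenius eigenvalue $\eta(p)$, and its filtration jumps at $-m$.

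\begin{prop}\label{prop:Family}
  There exist a smooth connected affinoid curve $C$, a point $x\in C(L)$, a subset $Z\subseteq C$ accumulating at $x$, a finite set of primes $S\ni p$, and
  \begin{itemize}
    \item a continuous pseudocharacter $t:\Gal_{\Q,S}\to\Or(C)$ of dimension $2n+1$,
    \item functions $u_\ell\in\Or(C)$ for $\ell\in S-\{p\}$,
    \item a continuous character $\delta:\Q_p^\times\to\Or(C)^\times$,
  \end{itemize}
  with the following properties.
  \begin{enumerate}
    \item $t_x$ is the trace of $A\oplus A^\vee\oplus V_{\Pi^+}$. We have $u_\ell(x)=\ell$, and $\delta_x(a)=a^j|a|^{-1}$ for some $j\in\Z$.
    \item For $z\in Z$, $t_z$ is the trace of a semisimple representation $\rho_z$ which is crystalline at $p$ and pure of weight 0. The number $u_\ell(z)$ is an eigenvalue of $\Phi_\ell$ on $\ker(\mathsf{N}\,|\wedge^2\rho_z)$, and there is a non-zero map $\sh{R}(\delta_z)\to D_\rig(\wedge^2\rho_z)$.
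  \end{enumerate}
\end{prop}
\begin{proof}
  Let $T$ be the diagonal torus of $\GSp_{2n}$, and let $\varrho$ be the half sum of the positive roots. Choose a neat level $K$ which is Iwahori at $p$, hyperspecial outside $S$, and a sufficiently deep principal congruence subgroup at $\ell\in S-\{p\}$. For such $\ell$, put
  \[
    U_\ell=\ell^{-\bra\varrho,\beta\ket}[K_\ell\beta(\ell)K_\ell].
  \]
  By \cite[\S4.1]{Casselman}, the non-zero eigenvalues of $U_\ell$ on a representation are exponents, and every exponent occurs once $K_\ell$ is small enough. Let $\mathbb{T}$ be the commutative algebra generated by the spherical Hecke operators outside $S$, the $U_\ell$, and the operators at $p$ indexed by the dominant monoid $T^+\subseteq T(\Q_p)$. By Proposition~\ref{prop:Cuspidal}, $\tilde\sigma$ gives an eigensystem $\theta$ of $\mathbb{T}$ in interior cohomology which corresponds to the exponent $\ell$ at every $\ell\in S$.

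  \emph{Step 1: interior classes deform.} This is \cite[Theorem 1.4.3(4)]{BP}, except that we have added the operators $U_\ell$. We recall the argument. Let $w$ run over the minimal coset representatives for the Siegel parabolic, and let $l(w)$ be its length. Boxer--Pilloni define finite slope cohomology groups $\h^i_w(\kappa)$, and $\h^i_{w,\mathrm{an}}(\nu)$ for $p$-adic weights $\nu$. We use their $+$ theory. Each group receives a map from a cuspidal version. The following facts hold for both versions, compatibly with this map and with all Hecke operators away from $p$ \cite[Theorem 1.2.1, \S1.4, \S6]{BP}.
  \begin{enumerate}[label=(\alph*)]
    \item There is a spectral sequence $E_1^{a,b}=\bigoplus_{l(w)=a}\h^{a+b}_w(\kappa)$ converging to classical cohomology.
    \item There is a spectral sequence converging to $\h^{a+b}_w(\kappa)$ whose term $E_1^{a,b}$ is a sum of groups $\h^b_{w,\mathrm{an}}(\nu)$ with $\nu$ algebraic. Here the action of $T^+$ is twisted by $\nu^{-1}$.
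    \item The cuspidal groups vanish in degrees $>l(w)$, and the others vanish in degrees $<l(w)$.
    \item Locally on weight space, the bounded slope parts of $\h^*_{w,\mathrm{an}}$ are computed by perfect complexes, compatibly with specialization.
  \end{enumerate}
  Consider a morphism of spectral sequences whose source lies in the rows $b\leq b_0$ and whose target lies in the rows $b\geq b_0$. The map on abutments factors through the map on $E_\infty^{*,b_0}$. Applying this to (a) and then to (b), we find $w$ and an algebraic weight $\nu$ such that the image of
  \[
    \h^{l(w)}_{w,\mathrm{an}}(\nu,\cusp)\to\h^{l(w)}_{w,\mathrm{an}}(\nu)
  \]
  contains $\theta$, with its restriction to $T^+$ multiplied by $\nu$.

  Let $R$ be the ring of functions on a small ball around $\nu$, and let $\sh{C}_\cusp\to\sh{C}$ be the complexes in (d). By (c), they can be represented by finite projective $R$-modules in degrees $\leq l(w)$ and $\geq l(w)$ respectively. Let $\sh{H}$ be the image of $\h^{l(w)}(\sh{C}_\cusp)$ in $\h^{l(w)}(\sh{C})$. It lies in a projective module, so it is torsion-free. Top degree cohomology commutes with base change, so the displayed map factors through the fibre of $\sh{H}$. Hence the image $\mathbb{T}_R$ of $R\otimes\mathbb{T}$ in $\operatorname{End}(\sh{H})$ is finite and torsion-free over $R$, and $\theta$ defines a point of it.

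  \emph{Step 2: choice of a curve.} Outside a proper closed subset of the ball, the formation of $\sh{H}$ commutes with specialization. Choose a regular dominant weight $\mu$ such that the line $\{\nu+s\mu\}$ is not contained in this subset. By going-down, there is an irreducible curve in $\operatorname{Sp}\mathbb{T}_R$ through our point which dominates the line. Let $C$ be its normalization, and let $x$ lie over our point.

  Let $Z$ consist of the points where $s$ is a sufficiently large positive integer, divisible by $p-1$ and by a large power of $p$. It accumulates at $x$. Slopes are bounded on $C$, so the small slope classicality theorems \cite[Theorem 1.3.2, \S6]{BP} apply at $z\in Z$. Therefore, $z$ occurs in classical interior cohomology and comes from a discrete automorphic representation $\tilde\sigma_z$. On $G$, its infinitesimal character is $\nu_z+\varrho=(\lambda_1,\dots,\lambda_n)$.

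  The integers $\lambda_1>\cdots>\lambda_n>0$ are far apart, so the Arthur parameter of $\tilde\sigma_z|_G$ is generic. It is a sum of self-dual cuspidal representations with regular integral infinitesimal character, which are tempered. Let $\eta_z$ be the character of $T(\Q_p)$ in the normalized Jacquet module of $\tilde\sigma_{z,p}$ selected by $z$. For each coroot $\check\alpha$, the valuation of $\eta_z(\check\alpha(p))$ is $-\bra\nu_z,\check\alpha\ket+O(1)$. The principal series of $\eta_z$ is therefore irreducible, and $\tilde\sigma_{z,p}$ is unramified. Let $\rho_z$ be the Galois representation attached to the parameter.

  \emph{Step 3: interpolation.} The traces of Frobenius on $\rho_z$ are eigenvalues of spherical Hecke operators. These preserve the integral structures on the overconvergent cohomologies, so they are power-bounded on $C$. After shrinking $C$, we obtain $t$ from \cite[Proposition 7.1.1]{Chenevier}, and $t_x$ is determined by the Satake parameters of $\sigma$.

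  Let $u_\ell$ be the eigenvalue of $U_\ell$. Shrinking $C$ again, it does not vanish. The constituents of $\tilde\sigma_{z,\ell}|_G$ are conjugate under the centralizer of $\beta$, so they have the same exponents. Thus Lemma~\ref{lem:Jacquet} gives the assertion about $u_\ell(z)$.

  Finally, the eigenvalues of $T^+$ extend to a character $\vartheta:T(\Q_p)\to\Or(C)^\times$. Put $\delta(a)=\vartheta(\beta(a))\,(a|a|)^{\bra\varrho,\beta\ket}$. Then $\delta_x$ has the stated form, and
  \[
    \delta_z(a)=a^{\lambda_1+\lambda_2}\,\eta_z(\beta(a)).
  \]
  Now $\eta_z(\beta(p))$ is a Frobenius eigenvalue on $D_\cris(\wedge^2\rho_z)$, and $-\lambda_1-\lambda_2$ is the smallest jump of its filtration. An eigenvector therefore defines a map of filtered modules $D_\cris(\sh{R}(\delta_z))\to D_\cris(\wedge^2\rho_z)$. By \cite{Berger}, it comes from a map of $(\varphi,\Gamma)$-modules.
\end{proof}

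\subsection{The extension class}\label{ss:Extension}
After replacing $C$ by a finite cover, we may assume that $t$ is the trace of a continuous representation $\mb{W}=\bigoplus_i\mb{W}_i$, where each $\mb{W}_i$ is a vector bundle with absolutely irreducible generic fibre, cf.~\cite[Lemma 7.8.11]{BC}. Discarding finitely many points of $Z$, we have $\mb{W}_z\simeq\rho_z$ for $z\in Z$. For weight reasons, $A$ occurs exactly once in $\mb{W}_x$, say in $\mb{W}_{1,x}$.

\begin{lemma}\label{lem:Lattice}
  The bundle $\mb{W}_1$ can be chosen so that $\mb{W}_{1,x}$ has a quotient $E$ which is a non-split extension
  \[
    0\to B\to E\to A\to0,
  \]
  where $B$ is an irreducible constituent of $A^\vee\oplus V_{\Pi^+}$.
\end{lemma}
\begin{proof}
  For $z\in Z$, the character $\det\mb{W}_{1,z}$ of $\Gal_\Q$ is crystalline and of weight 0, so it is unramified at $p$. By density, the same holds at $x$. Since $\det A$ is ramified at $p$, we have $\mb{W}_{1,x}\neq A$.

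  Choose $r\in L[\Gal_\Q]$ which acts as an idempotent of rank one on $A$ and as zero on the other constituents of $\mb{W}_x$. By Hensel's lemma, $r$ has an eigenvector $v\in\mb{W}_1\otimes\widehat{\Or}_{C,x}$ whose eigenvalue is 1 at $x$. By irreducibility, the Galois translates of $v$ span a lattice, and we modify $\mb{W}_1$ at $x$ accordingly.

  Every non-zero quotient of the new fibre is generated by $v$, so $r$ has the eigenvalue 1 on it. Hence $A$ is the only irreducible quotient. Now divide by a maximal proper subrepresentation of the kernel of $\mb{W}_{1,x}\to A$.
\end{proof}

Let $c\in\h^1(\Gal_{\Q,S},V_h\otimes B)$ be the class of $E$. Up to sign, it is also the class of the extension
\[
  0\to A\otimes B\to E'\to\det A\to0,\qquad E'=\wedge^2E/\wedge^2B.
\]

\begin{prop}\label{prop:Selmer}
  The class $c$ lies in $\h^1_f(\Q,V_h\otimes B)$.
\end{prop}
\begin{proof}
  Let $U$ be the kernel of $\wedge^2\mb{W}_x\to E'\to\det A$. The constituents of $\mb{W}_x$ other than $A$ are pure of weight 0 or $-1$. So $U$ has a filtration whose graded pieces are crystalline at $p$ and pure of weight at most 1 at every prime.

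  Let $\ell\in S-\{p\}$. The family $\wedge^2\mb{W}$ has a Weil--Deligne representation which is compatible with specialization \cite[Lemma 7.8.14]{BC}. The locus where $\mathsf{N}$ and $\Phi_\ell-u_\ell$ have a common kernel is Zariski closed and contains $Z$. Hence there is a non-zero $v\in\wedge^2\mb{W}_x$ with $\mathsf{N}v=0$ and $\Phi_\ell v=\ell v$. Applying \eqref{eqn:Purity} to the graded pieces shows that $v\notin U$. Averaging $v$ over the finite image of inertia gives a splitting of $E'$ at $\ell$, so $c$ is locally trivial there.

  At $p$, the cohomology of $D_\rig(\wedge^2\mb{W})\otimes\sh{R}(\delta^{-1})$ is computed by a perfect complex in degrees $[0,2]$, compatibly with base change \cite[Theorems 4.4.3, 4.4.5]{KPX}. The locus where $\h^0$ of the fibre is non-zero is therefore Zariski closed, and it contains $Z$. We get a non-zero, hence injective, map $\sh{R}(\delta_x)\to D_\rig(\wedge^2\mb{W}_x)$. It follows that $p$ is a Frobenius eigenvalue on $D_\cris(\wedge^2\mb{W}_x)$. It is not an eigenvalue on $D_\cris(U)$, so $D_\cris(E')\to D_\cris(\det A)$ is surjective. This is the Bloch--Kato condition at $p$.

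  At the primes outside $S$, the class is unramified.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Converse}]
  It remains to identify $B$. We have $V_h\otimes V_h=L(1)\oplus\ad^0V_h(1)$. The Selmer group of the first summand is $\Z^\times\otimes L=0$. By Poitou--Tate duality, that of the second has the same dimension as $\h^1_f(\Q,\ad^0V_h)$. This vanishes by \cite[Theorem 5.4]{NT}, unless $h$ has CM by a subfield of $\Q(\mu_{p^\infty})$. That case does not occur, since the level is prime to $p$.

  As $c\neq0$, Proposition~\ref{prop:Selmer} shows that $B\neq A^\vee$. By \eqref{eqn:Kato}, $B$ is not the auxiliary character $\chi$ either. So $B$ is a direct summand of $V_\Pi$, and $c$ is a non-zero element of $\h^1_f(\Q,V_h\otimes V_\Pi)$.
\end{proof}

\section{Quadratic twists}\label{sec:Twists}
We now take $p=2$ and fix a triple $\mb{f}$ satisfying Assumption~\ref{ass:Residual}. Let $\Or$ be the ring of integers of $L$, with uniformizer $\varpi$ and residue field $\F$. In this section, $S$ is the set of places dividing $2N_1N_2N_3\infty$, and $T\subseteq V=V_{\mb{f}}$ is a tensor product of stable lattices. It has a perfect alternating pairing with values in $\Or(1)$. Write $r(\mb{f})=\dim\h^1_f(\Q,V)$.

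Let $M=T/\varpi=M_1\otimes M_2\otimes M_3$, and let $\Gamma=\Gamma_1\times\Gamma_2\times\Gamma_3$ be the product of the three residual images. We use the assumption through the following consequences.
\begin{enumerate}[label=(\roman*)]
  \item $M$ is absolutely irreducible.
  \item Some $\gamma\in\Gal_\Q$ has no non-zero fixed vector on $M$. Indeed, $\Gamma_1\subseteq\mathrm{SL}_2(\F)$ is not a 2-group, and any non-trivial element of odd order in $\Gamma_1$ will do.
  \item $\h^1(\Gamma,M)=0$, since it injects into $\h^1(\Gamma_1,M_1)\otimes(M_2\otimes M_3)^{\Gamma_2\times\Gamma_3}$.
\end{enumerate}
We also recall from \cite{Prasad} that the local root number at a prime is $+1$ if one of the three local components is a principal series. At infinity, it is $-1$ if the weights are balanced (each is less than the sum of the other two), and $+1$ otherwise.

\subsection{Selmer groups at finite level}
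By purity, $\h^1(\Q_v,V)=0$ for $v\neq2$, and $\h^1(\Q_2,V)$ is a non-degenerate quadratic space of dimension 8. Let $\sh{L}$ be a Lagrangian subspace of it, for example $\h^1_f(\Q_2,V)$. Let $r(V,\sh{L})$ be the dimension of the Selmer group defined by $\sh{L}$.

On $T$, we impose the preimage of $\sh{L}$ at 2 and no condition at the other places. For non-zero $a\in\Or$, the images of these conditions are self-dual local conditions on $T/a$, and they define a Selmer group $\Sel_a$. By (i), it is identified with the $a$-torsion in the Selmer group of $V/T$. Put
\[
  Y(T,\sh{L})=\operatorname{im}(\Sel_{2\varpi}\to\Sel_\varpi).
\]

\begin{lemma}\label{lem:Flach}
  We have $\dim_\F Y(T,\sh{L})\geq r(V,\sh{L})$, and the two sides have the same parity.
\end{lemma}
\begin{proof}
  Let $e$ be the valuation of 2. The Selmer group of $V/T$ is $(L/\Or)^{r(V,\sh{L})}\oplus D$ with $D$ finite. The difference of the two sides is the number of cyclic summands of $D$ of length greater than $e$.

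  By \cite{Flach}, there is a perfect skew-symmetric $\Or$-bilinear pairing $b:D\times D\to L/\Or$. For each $j$, the form $\varpi^{j-1}b$ is non-degenerate on $D[\varpi^j]/(D[\varpi^{j-1}]+\varpi D[\varpi^{j+1}])$, whose dimension is the number of summands of length $j$. Since $2b(y,y)=0$, this form is alternating when $j>e$.
\end{proof}

\subsection{Variation of the Cassels--Tate pairing}\label{ss:Variation}
Let $\sh{D}$ be the set of positive square-free integers $d$ such that $d$ is a square at every place in $S$, and every prime factor $\ell$ of $d$ lies outside $S$ and satisfies $M^{\mathrm{Frob}_\ell}=0$. Comparing local signs gives $\varepsilon(\mb{f}_d)=\varepsilon(\mb{f})$ for $d\in\sh{D}$.

\begin{prop}\label{prop:Twisting}
  If $r(\mb{f})$ is even, then for some $\delta>0$ there are $\gg X/(\log X)^{1-\delta}$ integers $d\in\sh{D}$ up to $X$ with $r(\mb{f}_d)=0$.
\end{prop}
\begin{proof}
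  Take $\sh{L}=\h^1_f(\Q_2,V)$. For $d\in\sh{D}$, put $T_d=T\otimes\chi_d$ and $Y_d=Y(T_d,\sh{L})$. At $\ell\,|\,d$, the local cohomology of $M$ vanishes in all degrees. Since $T_d/2=T/2$, the groups $\Sel_2$ and $\Sel_\varpi$ do not depend on $d$.

  Give $M$ the $\F_2$-valued pairing $(m,m')=\Tr_{\F/\F_2}\bra m,m'\ket$. The sequence
  \[
    0\to M\xrightarrow{\ \iota\ }T_d/2\varpi\to T/2\to0,\qquad\iota(m)=2m,
  \]
  is exact with its local conditions. By \cite[Theorem 1.3]{MS}, it defines a pairing $P_d:\Sel_2\times\Sel_\varpi\to\F_2$ whose kernels are the images of the $2\varpi$-Selmer group of $T_d$. So the right kernel is $Y_d$, and the left kernel maps onto $Y_d$ under the reduction $x\mapsto\bar x$.

  \emph{Step 1: a formula for $P_d-P_1$.} Fix cocycles on $\Gal_{\Q,S}$ representing all $x\in\Sel_2$ and $y\in\Sel_\varpi$. The class $\bar x\cup y\in\h^2(\Gal_{\Q,S},\mu_2)$ is everywhere locally trivial, hence trivial. Choose a cochain $z=z_{x,y}$ with $\partial z=\bar x\cup y$. For $g$ with $M^g=0$, put
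  \[
    H_g(x,y)=z(g)+\big((g-1)^{-1}\bar x(g),\,y(g)\big).
  \]
  We claim that
  \begin{equation}\label{eqn:Variation}
    P_d=P_1+\sum_{\ell|d}H_{\mathrm{Frob}_\ell}.
  \end{equation}
  Recall the definition of $P_1(x,y)$ from \cite[Definition 3.2]{MS}. One lifts $x$ to a cochain $\tilde x$ valued in $T/2\varpi$, chooses $\epsilon$ with $\partial\epsilon=\iota^{-1}(\partial\tilde x)\cup y$, and chooses local cocycles $x_v$ which lift $x$ and satisfy the local conditions. Then
  \[
    P_1(x,y)=\sum_v\operatorname{inv}_v\big(\iota^{-1}(\tilde x-x_v)\cup y-\epsilon\big).
  \]
  Write $\chi_d=(-1)^\xi$. Twisting adds $\xi\cup\bar x$ to $\iota^{-1}(\partial\tilde x)$, so for $P_d$ we may use the same $\tilde x$ and the cochain $\epsilon+\xi\cup z$. If $x_v'$ are the new local lifts, then the term at $v$ changes by the invariant of
  \[
    \iota^{-1}(x_v-x_v')\cup y+\xi\cup z.
  \]
  For $v\in S$, we have $\xi=0$ locally and take $x_v'=x_v$. For $v\notin S$ prime to $d$, all cochains can be taken unramified. In both cases the invariant is zero.

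  At $\ell\,|\,d$, we have $x=\partial m$ locally. Take $x_\ell$ and $x_\ell'$ to be the untwisted and twisted coboundaries of a lift of $m$. The expression becomes $\xi\cup(\bar m\cup y+z)$. The second factor is an unramified homomorphism and $\xi$ is ramified, so the invariant is the value of the second factor at Frobenius. This proves \eqref{eqn:Variation}.

  \emph{Step 2: lowering the dimension.} Let $\sh{N}$ be the image of the evaluation map
  \[
    \ker(\Gal_{\Q,S}\to\Gamma)\to\Hom_\F(\Sel_\varpi,M).
  \]
  It is an $\F_2[\Gamma]$-submodule. By (i) and Wedderburn's theorem, $M$ has a basis $m_1,\dots,m_8$ for which the image of $\F_2[\Gamma]$ contains all matrix units. Hence $\sh{N}=\bigoplus_i\sh{U}\otimes m_i$ for an additive group $\sh{U}$ of $\F$-linear forms on $\Sel_\varpi$. By (iii), these forms have no common kernel. Order the basis so that $c=\bra m_1,m_2\ket\neq0$.

  Suppose that $\dim Y_d\geq2$. Choose $u,u'\in\sh{U}$ which are linearly independent on $Y_d$, and choose $g_1,g_2$ mapping to $u\otimes m_1$ and $u'\otimes m_2$. The cocycles $\bar x$ and $y$ vanish on the commutator $[g_1,g_2]$, so the equation $\partial z=\bar x\cup y$ gives
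  \begin{align*}
    H_{\gamma[g_1,g_2]}(x,y)+H_\gamma(x,y)=z([g_1,g_2])&=(\bar x(g_1),y(g_2))+(\bar x(g_2),y(g_1))\\
    &=\Tr_{\F/\F_2}\big(c\,u(\bar x)u'(y)+c\,u'(\bar x)u(y)\big).
  \end{align*}
  Let $F/\Q$ be a finite Galois extension through which $M$ and all our cocycles and cochains $z$ factor, and which contains $\sqrt{-1}$ and $\sqrt{q}$ for all primes $q\in S$. Choose distinct new primes $\ell,\ell'$ with Frobenius elements $\gamma$ and $\gamma[g_1,g_2]$ in $\Gal(F/\Q)$. They agree on the abelian part of $F$, so $d\ell\ell'\in\sh{D}$. By \eqref{eqn:Variation}, $P_{d\ell\ell'}-P_d$ is the form displayed above.

  Let $y\in Y_{d\ell\ell'}$. As $x$ runs over the left kernel of $P_d$, the pair $(u(\bar x),u'(\bar x))$ runs over $\F^2$. Therefore $u(y)=u'(y)=0$, and then $y\in Y_d$. The converse is clear, so
  \[
    Y_{d\ell\ell'}=Y_d\cap\ker u\cap\ker u'.
  \]
  The dimension has dropped by exactly two.

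  \emph{Step 3: counting.} By Lemma~\ref{lem:Flach}, $\dim Y_1$ is even, so we reach some $d_0\in\sh{D}$ with $Y_{d_0}=0$. By \eqref{eqn:Variation}, the pairing is unchanged if we multiply $d_0$ by an even number of new primes with Frobenius $\gamma$ in $\Gal(F/\Q)$. For all such products $d$, Lemma~\ref{lem:Flach} gives $r(\mb{f}_d)=0$. The primes in question form a Chebotarev set of some density $\delta>0$, and the count follows from the Landau--Delange method, cf.~\cite[\S2]{Serre}.
\end{proof}

\subsection{Changing the parity}
\begin{prop}\label{prop:Flip}
  There exists a triple $\mb{f}'$ satisfying Assumption~\ref{ass:Residual}, with all weights greater than 2, such that $\varepsilon(\mb{f}')=-\varepsilon(\mb{f})$ and $r(\mb{f}')\not\equiv r(\mb{f})\pmod2$.
\end{prop}
\begin{proof}
  Choose a 2-stabilization of each $f_i$ of smallest slope, which is then non-critical. Let $C_i$ be a small neighbourhood of a point above it in the normalized eigencurve \cite{Buzzard}. It carries a Galois representation, which we twist to have cyclotomic determinant. The associated $(\varphi,\Gamma)$-module has a triangulation $\mb{D}_i^+\subseteq\mb{D}_i$ interpolating the refinements \cite[\S6]{KPX}.

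  Let $\mb{V}$ be the resulting family over $C_1\times C_2\times C_3$, and let $x$ be the point given by $\mb{f}$. Omitting the Tate twist from the notation, $D_\rig(\mb{V})$ has two submodules of rank four,
  \[
    \mb{D}^{\mathrm{unb}}=\mb{D}_1^+\otimes\mb{D}_2\otimes\mb{D}_3,\qquad
    \mb{D}^{\mathrm{bal}}=\mb{D}_1^+\otimes\mb{D}_2^+\otimes\mb{D}_3+\mb{D}_1^+\otimes\mb{D}_2\otimes\mb{D}_3^++\mb{D}_1\otimes\mb{D}_2^+\otimes\mb{D}_3^+.
  \]
  Here the forms are ordered so that $f_1$ has the largest weight. Both submodules are isotropic, and their intersection has rank three.

  At $x$, all crystalline Frobenius eigenvalues have weight $-1$, so the eight graded pieces have no $\h^0$ or $\h^2$. After shrinking the $C_i$, the $\h^1$ of our two submodules are therefore Lagrangian subbundles $\sh{L}^{\mathrm{unb}}$ and $\sh{L}^{\mathrm{bal}}$ of $\h^1(\Q_2,\mb{V})$, meeting in rank three.

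  At a non-critical classical point with balanced weights, $\mb{D}^{\mathrm{bal}}$ carries exactly the negative jumps of the Hodge filtration. Comparing dimensions shows that $\sh{L}^{\mathrm{bal}}$ specializes to $\h^1_f$ there. The same holds for $\sh{L}^{\mathrm{unb}}$ when the first weight is at least the sum of the other two. Let $\sh{L}$ be the bundle which gives $\h^1_f$ at $x$, and let $\sh{L}'$ be the other one.

  By Poitou--Tate duality, the image of $\h^1(\Gal_{\Q,S},V)$ in $\h^1(\Q_2,V)$ is Lagrangian. The subspaces $\sh{L}_x$ and $\sh{L}'_x$ meet in codimension one, so they lie in different families of Lagrangians. Their intersections with a third Lagrangian thus have dimensions of opposite parity, and
  \begin{equation}\label{eqn:Flip}
    r(V,\sh{L}'_x)\not\equiv r(\mb{f})\pmod2.
  \end{equation}

  Choose classical points $x_m\to x$ whose weights are large and lie in the region where $\sh{L}'$ gives $\h^1_f$. Their residue fields have bounded degree, so we may assume they are defined over $L$. They come from triples $\mb{f}_m$ of newforms of odd level. Trivialize $\mb{V}$ by a basis which spans $T$ at $x$. For large $m$, it spans a stable lattice $T_m$ at $x_m$, and $T_m/2\varpi=T/2\varpi$.

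  We claim that the local conditions defined by $\sh{L}'$ on these modules also agree. At $v\in S$, the condition is the reduction of the integral elements in a finite-dimensional space of cocycles. This space is spanned by the coboundaries and, if $v=2$, by cocycles representing a basis of $\sh{L}'$. It has constant dimension and varies continuously inside the Banach space of continuous maps $\Gal_{\Q_v}\to L^8$. So the reduction of its unit ball is eventually constant, which proves the claim.

  Hence $Y(T_m,\sh{L}'_{x_m})=Y(T,\sh{L}'_x)$ for large $m$. Lemma~\ref{lem:Flach} and \eqref{eqn:Flip} give $r(\mb{f}_m)\not\equiv r(\mb{f})\pmod 2$.

  Finally, we compare root numbers. At an odd prime, the inertial types are constant on $C_i$. A tempered principal series remains a principal series nearby, since no monodromy can appear. A discrete series with trivial central character is isolated in its inertial class, so it is locally constant. The finite local signs of $\mb{f}_m$ and $\mb{f}$ therefore agree for large $m$, whereas the archimedean signs differ. We take $\mb{f}'=\mb{f}_m$.
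\end{proof}

\begin{cor}\label{cor:Parity}
  If $\varepsilon(\mb{f})=+1$, then $r(\mb{f})$ is even.
\end{cor}
\begin{proof}
  Otherwise, Proposition~\ref{prop:Flip} gives $\mb{f}'$ with $\varepsilon(\mb{f}')=-1$ and $r(\mb{f}')$ even. By Proposition~\ref{prop:Twisting}, it has a twist of odd level with root number $-1$ and trivial Selmer group. This contradicts Corollary~\ref{cor:Triple}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Twists}}
Part (1) follows by combining Corollary~\ref{cor:Parity}, Proposition~\ref{prop:Twisting}, and Corollary~\ref{cor:Triple}.

For part (2), we take $L=\Q_2$ and apply \cite[Theorem 2.14]{Smith} to $V/T$ with the Bloch--Kato local conditions. We need to check that this module is in the alternating case \cite[Case 2.13]{Smith}.
\begin{itemize}
  \item It has alternating structure, given by the pairing on $T$ and the self-duality of $\h^1_f$.
  \item It is uncofavored and all of its twists are favored, because $M$ is irreducible.
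  \item The only equivariant automorphism of $M$ is the identity, by (i) and the fact that $\F=\F_2$.
  \item It has no non-zero universal Selmer element. Such a class is trivial on every procyclic subgroup, so it is inflated from $\h^1(\Gamma,M)$, which vanishes by (iii).
\end{itemize}
Smith's theorem states that, among the twists with any prescribed behaviour at $S$, the sequence of $2^j$-Selmer ranks is distributed like the successive kernel dimensions of random alternating matrices over $\F_2$. In particular, $r(\mb{f}_d)\leq1$ for a set of $d$ of density one.

Let $d$ be in this set and prime to $2N_1N_2N_3$. Then $\mb{f}_d$ satisfies Assumption~\ref{ass:Residual}. If $\varepsilon(\mb{f}_d)=+1$, then $r(\mb{f}_d)=0$ by Corollary~\ref{cor:Parity}, so $L(\frac12,\mb{f}_d)\neq0$ by Corollary~\ref{cor:Triple}. If $\varepsilon(\mb{f}_d)=-1$, then the central value vanishes by the functional equation. \qed

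\begin{thebibliography}{BLGGT14}

\bibitem[AGI+24]{AGIKMS} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez, and S.~W.~Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.

\bibitem[Art93]{ArthurElliptic} J.~Arthur, \emph{On elliptic tempered characters}, Acta Math. 171 (1993).

\bibitem[Art13]{Arthur} J.~Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. 61, 2013.

\bibitem[BLGGT14]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty, and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem[BC09]{BC} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[Ber08]{Berger} L.~Berger, \emph{\'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es}, Ast\'erisque 319 (2008).

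\bibitem[BP21]{BP} G.~Boxer and V.~Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.

\bibitem[BT26]{BT} A.~Burungale and Y.~Tian, \emph{A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem}, arXiv:2611.11566.

\bibitem[Buz07]{Buzzard} K.~Buzzard, \emph{Eigenvarieties}, in $L$-functions and Galois representations, LMS Lecture Note Ser. 320, 2007.

\bibitem[Cas95]{Casselman} W.~Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

\bibitem[Che04]{Chenevier} G.~Chenevier, \emph{Familles $p$-adiques de formes automorphes pour $\GL_n$}, J. Reine Angew. Math. 570 (2004).

\bibitem[CD05]{CD} G.~Chinta and A.~Diaconu, \emph{Determination of a $\GL_3$ cuspform by twists of central $L$-values}, Int. Math. Res. Not. (2005).

\bibitem[Fla90]{Flach} M.~Flach, \emph{A generalisation of the Cassels--Tate pairing}, J. Reine Angew. Math. 412 (1990).

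\bibitem[FH95]{FH} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. 142 (1995).

\bibitem[HD26]{HD} C.~Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[Har90]{Harris} M.~Harris, \emph{Automorphic forms and the cohomology of vector bundles on Shimura varieties}, in Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.

\bibitem[HS12]{HS} K.~Hiraga and H.~Saito, \emph{On $L$-packets for inner forms of $\mathrm{SL}_n$}, Mem. Amer. Math. Soc. 215 (2012).

\bibitem[Kat04]{Kato} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).

\bibitem[KPX14]{KPX} K.~Kedlaya, J.~Pottharst, and L.~Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

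\bibitem[Kis03]{Kisin} M.~Kisin, \emph{Overconvergent modular forms and the Fontaine--Mazur conjecture}, Invent. Math. 153 (2003).

\bibitem[KL20]{KL} C.~I.~Kuan and D.~Lesesvre, \emph{Quadratic twists of central values for $\GL(3)$}, arXiv:2003.06645.

\bibitem[LTX+22]{LTXZZ} Y.~Liu, Y.~Tian, L.~Xiao, W.~Zhang, and X.~Zhu, \emph{On the Beilinson--Bloch--Kato conjecture for Rankin--Selberg motives}, Invent. Math. 228 (2022).

\bibitem[Mor23]{Morgan} A.~Morgan, \emph{Hasse principle for Kummer varieties in the case of generic $2$-torsion}, arXiv:2309.02374.

\bibitem[MS21]{MS} A.~Morgan and A.~Smith, \emph{The Cassels--Tate pairing for finite Galois modules}, arXiv:2103.08530.

\bibitem[Mun22]{MundyG2} S.~Mundy, \emph{Eisenstein series for $G_2$ and the symmetric cube Bloch--Kato conjecture}, arXiv:2202.03585.

\bibitem[Mun26]{MundyMonodromy} S.~Mundy, \emph{Degeneration of monodromy in the theory of Eisenstein congruences for classical groups}, arXiv:2609.04703.

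\bibitem[Nek07]{Nekovar} J.~Nekov\'a\v{r}, \emph{On the parity of ranks of Selmer groups III}, Doc. Math. 12 (2007).

\bibitem[NT21]{NTSym} J.~Newton and J.~Thorne, \emph{Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES 134 (2021).

\bibitem[NT23]{NT} J.~Newton and J.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Ope26]{OA} OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint, 2026.

\bibitem[PX14]{PX} J.~Pottharst and L.~Xiao, \emph{On the parity conjecture in finite-slope families}, arXiv:1410.5050.

\bibitem[Pra90]{Prasad} D.~Prasad, \emph{Trilinear forms for representations of $\GL(2)$ and local $\epsilon$-factors}, Compositio Math. 75 (1990).

\bibitem[RY23]{RY} M.~Radziwi\l\l{} and L.~Yang, \emph{Non-vanishing of twists of $\GL_4(\A_\Q)$ $L$-functions}, arXiv:2304.09171.

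\bibitem[Ram00]{Ramakrishnan} D.~Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. 152 (2000).

\bibitem[Ser76]{Serre} J.-P.~Serre, \emph{Divisibilit\'e de certaines fonctions arithm\'etiques}, Enseign. Math. 22 (1976).

\bibitem[She82]{Shelstad} D.~Shelstad, \emph{$L$-indistinguishability for real groups}, Math. Ann. 259 (1982).

\bibitem[SU06a]{SU1} C.~Skinner and E.~Urban, \emph{Sur les d\'eformations $p$-adiques de certaines repr\'esentations automorphes}, J. Inst. Math. Jussieu 5 (2006).

\bibitem[SU06b]{SU2} C.~Skinner and E.~Urban, \emph{Vanishing of $L$-functions and ranks of Selmer groups}, Proc. ICM 2006, vol.~II.

\bibitem[Smi22]{Smith} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II}, arXiv:2207.05143.

\bibitem[Tad09]{Tadic} M.~Tadi\'c, \emph{$\GL(n,\C)^\wedge$ and $\GL(n,\R)^\wedge$}, Contemp. Math. 489 (2009).

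\bibitem[Vog79]{Vogan} D.~Vogan, \emph{Irreducible characters of semisimple Lie groups II}, Duke Math. J. 46 (1979).

\bibitem[Wan19]{Wan} X.~Wan, \emph{Iwasawa theory for $\mathrm{U}(r,s)$, Bloch--Kato conjecture and functional equation}, arXiv:1908.07205.

\bibitem[Xu17]{Xu} B.~Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $\Sp(N)$ and $\mathrm{SO}(N)$}, Manuscripta Math. 154 (2017).

\end{thebibliography}

\end{document}
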